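\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ds}{\operatorname{dist}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Limiting distribution of thin group orbits in moduli spaces of rank $k$ discrete subgroups in $d$-space}
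\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the limiting distribution, along growing norm balls, of the orbits of a Zariski dense Anosov subgroup of $\SL(d,\R)$ in the space $X_{k,d}$ of rank $k$ discrete subgroups of $\R^d$ up to scaling. The limit exists for every $2\le k<d$, every norm and every starting point. In contrast with the case of lattices, it does not depend on the starting point, and it is the Haar measure on each fibre of $X_{k,d}$ over the Grassmannian. The proof also gives equidistribution of infinite orbits in $G/\La$, for $G$ simple of any rank. It allows cusps, and for Borel Anosov groups it applies to Riemannian balls.
\end{abstract}

\section{Introduction}

Let a discrete subgroup $\Ga$ of a Lie group $G$ act on a homogeneous space $X$. How are the points $\ga x$ distributed when $\ga$ runs through a large norm ball? For lattices there is a well developed answer, which begins with Ledrappier \cite{Led} and includes the theorems of Oh \cite{Oh} and Gorodnik--Weiss \cite{GW} for $X=G/\La$. Bersudsky and Xing \cite{BX} treated the moduli space of rank $m$ discrete subgroups of $\R^{m+1}$. Lattices in $\operatorname{SO}(n,1)$ and $\SL(2,\R)$ acting on such moduli spaces are studied in \cite{BS,BKL}. All these works transfer the problem to the quotient by the lattice, which has finite volume.

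The random walk theorem that prompted \cite{BX} needs no lattice. Sargent and Shapira \cite{SS} proved equidistribution on the space of rank $2$ discrete subgroups of $\R^3$ for all compactly supported Zariski dense walks in $\SL(3,\R)$; see also \cite{GLS}. For $G/\La$, Zariski dense walks equidistribute by Benoist--Quint \cite{BQ1,BQ3} and B\'enard--He \cite{BH}. Deterministic averages over groups of infinite covolume are less understood. Maucourant--Schapira \cite{MS} treated Fuchsian groups acting on the plane. Gekhtman--Taylor--Tiozzo \cite{GTT} treated hyperbolic groups acting on $G/\La$, with a Ces\`aro average over spheres of a word metric. In this paper we prove the norm ball theorem, with no extra averaging, for thin groups in arbitrary rank.

In what follows $G$ is the identity component of a noncompact simple real algebraic group, and $X$ is one of the following spaces.
\begin{itemize}
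\item[(A)] $X=G/\La$, where $\La$ is a lattice.
\item[(B)] $G=\SL(d,\R)$, and $X=X_{k,d}$ is the space of homothety classes of rank $k$ discrete subgroups of $\R^d$, where $2\le k<d$.
\end{itemize}
Both are bundles $\pi:X\to G/Q$ with $Q$ parabolic. The base is a point in case (A), and the Grassmannian of $k$-planes in case (B). The fibre over $p$ is a homogeneous space with an invariant probability measure $m_p$.

Let $\tau:G\to\SL(V)$ be a nontrivial irreducible proximal representation. A finitely generated group $\Ga\le G$ is \emph{$\tau$-Anosov} if the ratio $s_2/s_1$ of the two largest singular values of $\tau(\ga)$ decays exponentially in the word length of $\ga$. Every Anosov subgroup is $\tau$-Anosov for some $\tau$, and $\Ga$ is \emph{Borel Anosov} if it is so for all $\tau$. Given a norm on $\operatorname{End}(V)$, put $\Ga_T=\{\ga\in\Ga:\|\tau(\ga)\|\le T\}$.

\begin{theorem}\label{main}
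Let $\Ga\le G$ be Zariski dense and $\tau$-Anosov, and fix any norm on $\operatorname{End}(V)$. There is a probability measure $\nu_\Ga$ on $G/Q$ such that, for every $x\in X$ with infinite orbit and every bounded continuous function $f$,
\begin{equation}\label{eq:main}
\lim_{T\to\infty}\frac1{\#\Ga_T}\sum_{\ga\in\Ga_T}f(\ga x)=\int_{G/Q}m_p(f)\,d\nu_\Ga(p).
\end{equation}
The same holds if $\Ga$ is only admissible, in the sense of Definition \ref{adm}, for the highest weight of $\tau$.
\end{theorem}

Admissible groups may contain unipotent elements. They include the relatively Morse groups of \cite{KL}. The measure $\nu_\Ga$ is the image of a Patterson--Sullivan measure multiplied by an explicit density, which is constant for the Hilbert--Schmidt norm; see \eqref{density}. In higher rank, the Riemannian distance orders $\Ga$ differently from a norm, and we treat it as well.

\begin{theorem}\label{riem}
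Let $\Ga\le G$ be Zariski dense and Borel Anosov, and let $o$ be a point of the symmetric space of $G$. Then the conclusion of Theorem \ref{main} holds, for a suitable $\nu_\Ga$, with $\Ga_T=\{\ga:\ds(o,\ga o)\le T\}$.
\end{theorem}

\subsection{Main motivating example -- $k$-lattices in $d$-space}

In case (B) every orbit is infinite, by Zariski density. So \eqref{eq:main} holds at \emph{every} point of $X_{k,d}$. The \emph{shape} of a rank $k$ discrete subgroup is its class modulo rotations and dilations. Every $m_p$ projects to the same natural probability measure on the space of shapes, and we obtain the following.

\begin{corollary}
Let $\Ga\le\SL(d,\R)$ be Zariski dense and Anosov for the standard representation, and let $\La_0\subset\R^d$ be a discrete subgroup of rank $2\le k<d$. For any norm, the shapes of $\ga\La_0$, $\ga\in\Ga_T$, equidistribute with respect to the natural measure. They are asymptotically independent of the planes spanned by $\ga\La_0$.
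\end{corollary}

Take for example a Zariski dense Schottky subgroup of $\SL(d,\Z)$ and $\La_0=\Z^k$. The orbit is a very sparse family of primitive subgroups of $\Z^d$, yet it follows the law that Schmidt \cite{Sch} found for the full family ordered by covolume.

For lattices the answer is different. By \cite{BX}, the limit on $X_{d-1,d}$ then has a nonconstant density on the fibres, which depends on $x$. In particular, Zariski density alone does not imply \eqref{eq:main}. Our results give no rate of convergence.

\subsection{Paper organization}

Two statements replace the duality principle. Section \ref{sec:green} shows that the weighted counting measure of $\Ga$ is exactly the Green function of a random walk with an exponential moment. This is in the tradition of Lyons--Sullivan \cite{LS}, Connell--Muchnik \cite{CM} and Li's appendix to \cite{LNP}, where boundary measures are realized as stationary measures. Section \ref{sec:renewal} proves a renewal theorem on $X$ for such walks, in the spirit of Kesten \cite{Kes}. It uses no hyperbolicity of $\Ga$. Section \ref{sec:final} combines the two.

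\section*{Notations and conventions}

We fix a maximal compact subgroup $K$ and a minimal parabolic subgroup $P=MAN\subseteq Q$. We write $\mathfrak a=\operatorname{Lie}A$ and $r=\dim\mathfrak a$. The Cartan projection is $\kappa$, and the Iwasawa cocycle is $\sigma:G\times G/P\to\mathfrak a$. If $g\in\mathsf k e^{\kappa(g)}K$ with $\mathsf k\in K$, we put $\xi^+_g=\mathsf kP$. For $\xi=gP$ we write $m_\xi=m_{gQ}$. Representations carry $K$-invariant Euclidean norms for which $A$ is symmetric. Until Section \ref{sec:final}, $\|\cdot\|$ is the operator norm. The letters $c,C$ denote positive constants that may change from line to line, and $\mu^n$ is a convolution power.

Let $\tau_i$ be finitely many nontrivial irreducible proximal representations, with highest weights $\psi_i$. Let $\psi=\sum c_i\psi_i$ with $c_i>0$. We measure size by
\[
\ell(g)=\psi(\kappa(g))=\sum_i c_i\log\|\tau_i(g)\|.
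\]
This function is subadditive, and $\ell\asymp|\kappa|$ because $G$ is simple. We put $\sigma_\psi=\psi\circ\sigma$, so that $\sigma_\psi(g,\xi)\le\ell(g)$. The \emph{exponent} of a subset of $\Ga$ is the infimum of the $s>0$ for which $\sum e^{-s\ell(\ga)}$ converges over that subset. The exponent of $\Ga$ is $\delta$.

\section{Norm balls as Green functions}\label{sec:green}

\begin{definition}\label{adm}
The group $\Ga$ is \emph{admissible} for $\psi$ if it acts properly and isometrically on a proper geodesic Gromov hyperbolic space $(\mathcal H,o)$ so that the following hold.
\begin{itemize}
\item[(D)] For some choice of $K$, there are an equivariant map $p\mapsto g_pK$ from $\mathcal H$ to $G/K$ with $g_o=e$, and $\zeta_0>0$, such that for all $p,q,i$,
\[
\ell(g_p^{-1}g_q)\ll1+\ds(p,q),\qquad \frac{s_2}{s_1}\big(\tau_i(g_p^{-1}g_q)\big)\ll e^{-\zeta_0\ds(p,q)}.
\]
\item[(G)] For some $D\ge1$, the following set $\Ga_D$ has exponent less than $\delta$. Let $\mathcal N$ be the closed $D$-neighbourhood of $\Ga o$. Then $\ga\in\Ga_D$ if some nontrivial geodesic from $\bar B(o,D)$ to $\bar B(\ga o,D)$ has interior disjoint from $\mathcal N$.
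\end{itemize}
\end{definition}

Condition (G) is the growth gap of \cite{Yang,ST}. A group that is $\tau_i$-Anosov for all $i$ is hyperbolic \cite{BPS}. It is admissible, with $\mathcal H$ its Cayley graph and $\Ga_D=\emptyset$. For a relatively Morse group, take the Gromov model for $\mathcal H$. Then $\Ga_D$ lies in finitely many two-sided translates of peripheral subgroups, and these have smaller exponent by \cite{CZZ}.

\begin{proposition}\label{green}
Let $\Ga$ be Zariski dense and admissible. There are $\e_0>0$ and a probability measure $\mu$ on $\Ga$, charging every element and having a finite exponential moment, such that
\[
\sum_{n\ge1}\mu^n(\ga)=\e_0\,e^{-\delta\ell(\ga)}\qquad(\ga\in\Ga).
\]
\end{proposition}

Write $\ell(p,q)=\ell(g_p^{-1}g_q)$. Inside $\ell(\cdot,\cdot)$ and $\ds$ we write $h$ for $ho$. For $h\in\Ga$ and $q\in\mathcal H$, choose a point $m=m(h,q)$ of $[o,q]$, at integer distance from $q$, which is within bounded distance of both $[o,ho]$ and $[ho,q]$. Put
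\[
\Phi(h,q)=e^{-\delta(\ell(o,h)+\ell(h,q)-\ell(o,q))},\qquad \Phi^*(h,q)=e^{-\zeta_0\ds(m,q)}\,\Phi(h,q).
\]

We also record the visits of $[o,\ga o]$ to $\mathcal N$. Let $q_0=o$, and let $q_{j+1}$ be the first point of $\mathcal N$ on this geodesic at distance at least $1$ beyond $q_j$. The last such point, $q_{n(\ga)}$, is within distance $1$ of $\ga o$. Choose $h_j\in\Ga$ with $\ds(h_j,q_j)\le D$. If $n(\ga)\ge1$, take $h_0=e$ and $h_{n(\ga)}=\ga$.

\begin{lemma}\label{visits}
For every $c>0$ there is $\zeta>0$ such that $\sum_\ga e^{-c\,n(\ga)-(\delta-\zeta)\ell(\ga)}<\infty$.
\end{lemma}

\begin{lemma}\label{kernel}
There is $\zeta>0$ such that the following hold uniformly.
\begin{itemize}
\item[(a)] $\sum_h\Phi(h,q)\ll1+\ds(o,q)$ and $\sum_h\Phi^*(h,q)e^{\zeta\ds(h,q)}\ll1$.
\item[(b)] If $\ds(q,q')\le1$, then $|\Phi(h,q)-\Phi(h,q')|\ll\Phi^*(h,q)$.
\item[(c)] If $q\in[o,q']$, then $\Phi(h,q)-\Phi(h,q')\le C\Phi^*(h,q)$. If moreover $ho$ is within distance $D$ of $[q,q']$, then $\Phi(h,q')\gg1$ and $\Phi(h,q)\ll\Phi^*(h,q)$.
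\end{itemize}
\end{lemma}

\subsection{Proof of Proposition \ref{green} from Lemmata \ref{visits} and \ref{kernel}}

Let $J=e^{-\delta\ell}$. We solve the equation $\mu=\e_0(J-\mu*J)$. The main point is to show that the solution is positive.

For $R\in[0,1]^\Ga$ and $q\in\mathcal H$ put
\[
\hat R(q)=1-\e_0\sum_hR(h)\Phi(h,q).
\]
By Lemma \ref{kernel}(a), the map $R\mapsto\big(\max(\hat R(\ga o),0)\big)_\ga$ is continuous for the product topology. By the Schauder--Tychonoff theorem it has a fixed point $R$, and clearly $R\not\equiv0$.

\emph{Positivity.} Put $R^*(q)=\max_hR(h)e^{-\zeta\ds(h,q)}>0$. The function $\log R^*$ is $\zeta$-Lipschitz. Lemma \ref{kernel}(a,b) gives
\begin{equation}\label{harnack}
|\hat R(q)-\hat R(q')|\le C\e_0R^*(q)\qquad\text{if }\ds(q,q')\le1 .
\end{equation}
Let $h$ realize the maximum defining $R^*(q)$. At the point of $[ho,q]$ at distance $j$ from $ho$, the function $R^*$ equals $R(h)e^{-\zeta j}$. Also $\hat R(ho)=R(h)$. We sum \eqref{harnack} along this geodesic and fix $\e_0$ small. This gives
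\[
\hat R(q)\ge R(h)\Big(1-C\e_0\sum_{j\ge0}e^{-\zeta j}\Big)\ge\tfrac12R^*(q)>0 .
\]
Hence $R(\ga)=\hat R(\ga o)>0$ for all $\ga$. In terms of $\mu=\e_0RJ$, this says
\begin{equation}\label{resolvent}
\e_0J=\mu+\mu*(\e_0J).
\end{equation}

\emph{Exponential moment.} Fix $\ga$ and put $R_j=R^*(q_j)$. By the above, $R(h_j)\asymp R_j$ and $\hat R(q_j)\ll R_j$. For each $i$,
\[
\hat R(q_i)\ge\hat R(q_i)-\hat R(\ga o)=\e_0\sum_hR(h)\big(\Phi(h,\ga o)-\Phi(h,q_i)\big).
\]
By Lemma \ref{kernel}(c), every bracket is at least $-C\Phi^*(h,q_i)$. For $h=h_j$ with $j>i$, it is at least $c-C\Phi^*(h,q_i)$. By Lemma \ref{kernel}(a), $\sum_hR(h)\Phi^*(h,q_i)\ll R_i$. Each $h$ occurs boundedly often among the $h_j$, so
\[
\sum_{j>i}R_j\ll R_i .
\]
These tail sums therefore decrease geometrically, and $R(\ga)\ll e^{-c\,n(\ga)}$. By Lemma \ref{visits}, $\sum\mu(\ga)e^{s\ell(\ga)}<\infty$ for some $s>0$.

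\emph{Total mass.} We have $\mu*J\le J$. Multiply by $e^{-s\ell}$ with $s>0$ and sum over $\Ga$. Subadditivity gives $\sum\mu e^{-s\ell}\le1$, so $\mu(\Ga)\le1$. Iterating \eqref{resolvent} gives $\e_0J=\sum_{j=1}^n\mu^j+\e_0\mu^n*J$. In particular $\mu^n\to0$ pointwise. Since $J$ vanishes at infinity, $\mu^n*J\to0$ pointwise, which proves the identity.

Finally, suppose $\mu(\Ga)<1$. Then $\sum\mu e^{s\ell}<1$ for small $s>0$, and so $\sum Je^{s\ell}<\infty$. This contradicts the definition of $\delta$.\qed

\subsection{Proving Lemmata \ref{visits} and \ref{kernel}}

By (D), $1+\ell(p,q)\asymp1+\ds(p,q)$. Along a geodesic, (D) produces a bounded dominated sequence of matrices. For such sequences, the norm of a product is comparable to the product of the norms of any initial block and the remaining block \cite[Lemma 2.5 and Appendix A]{BPS}. So for $q$ within bounded distance of $[p,p']$,
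\begin{equation}\label{additive}
\ell(p,p')=\ell(p,q)+\ell(q,p')+O(1),
\end{equation}
and the same holds for each $\log\|\tau_i(\cdot)\|$ separately.

\begin{proof}[Proof of Lemma \ref{visits}]
There is a finite set $\Sigma$ such that every $h_j^{-1}h_{j+1}$ lies in $\Sigma\cup\Sigma\Ga_D\Sigma$. By \eqref{additive}, $\sum_j\ell(h_j^{-1}h_{j+1})\le\ell(\ga)+Cn(\ga)$. Choose $s<\delta$ larger than the exponent of $\Ga_D$. Then $\sum_{n(\ga)=n}e^{-s\ell(\ga)}\le C^{n+1}$. For $t\in(0,1)$ and $s'>\delta$, H\"older's inequality gives
\[
\sum_{n(\ga)=n}e^{-(ts+(1-t)s')\ell(\ga)}\ll_{s'}C^{tn}.
\]
Choose $t$ with $C^t<e^c$, and then $s'$ with $ts+(1-t)s'<\delta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{kernel}]
We first show that for small $\zeta$,
\begin{equation}\label{summable}
\sup_{q\in\mathcal H}\ \sum_h e^{-\delta(\ell(q,h)+\ell(h,q))+\zeta\ds(q,h)}<\infty .
\end{equation}
After translating $q$, we may assume that $\Delta(h):=\ell(h,q)-\ell(o,q)\ge0$ for all $h$. By subadditivity, $\ell(q,h)+\ell(h,q)\ge\ell(h)+\Delta(h)$.

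Consider the points $h_jo$ attached to $[o,ho]$. Each is within bounded distance of $[o,q]$ or of $[ho,q]$, and $\ell(h_j,q)\ge\ell(o,q)$. By \eqref{additive}, $\ell(o,h_j)\le C$ in the first case, and $\ell(h,h_j)\le\Delta(h)+C$ in the second. Hence $n(h)\ll1+\Delta(h)$. The term of \eqref{summable} is thus $\ll e^{-(\delta-C\zeta)\ell(h)-c\,n(h)}$, with $c$ independent of small $\zeta$. Lemma \ref{visits} now gives \eqref{summable}.

By \eqref{additive}, $\Phi(h,q)\asymp e^{-\delta(\ell(m,h)+\ell(h,m))}$. Take $\zeta<\zeta_0$, group the $h$ according to $m$, and apply \eqref{summable} at $m$. This proves (a). The last sentence of (c) also follows from \eqref{additive}, since in that case $m$ is within bounded distance of $q$.

The remaining assertions are trivial when $\ds(m,q)$ is bounded, so assume it is large. Then the four geodesics from $p\in\{o,ho\}$ to $p'\in\{q,q'\}$ pass near $m$ and then near $q$. In each $\tau_i$, write $g_p^{-1}g_{p'}=A_pA_0A'_{p'}$ with $A_p=g_p^{-1}g_m$ and $A_0=g_m^{-1}g_q$. By (D), $A_0/\|A_0\|=v\otimes l+O(e^{-\zeta_0\ds(m,q)})$ for a unit vector $v$ and a unit covector $l$. By \eqref{additive}, the norm of the product is comparable to the product of the three norms. Therefore
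\[
\log\|A_pA_0A'_{p'}\|=\log\|A_0\|+\log|A_pv|+\log|lA'_{p'}|+O(e^{-\zeta_0\ds(m,q)}).
\]
The main terms cancel in the ratio $\Phi(h,q')/\Phi(h,q)$, which is therefore $1+O(e^{-\zeta_0\ds(m,q)})$.
\end{proof}

\section{Equidistribution of renewal measures}\label{sec:renewal}

In this section $\Ga\le G$ is any discrete Zariski dense subgroup. We fix a probability measure $\mu$ on $\Ga$ that charges every element and has a finite exponential moment. Let $\cG=\sum_{n\ge0}\mu^n$, and let $\nu$ be the stationary measure on $G/P$. Call $F:\Ga\to[0,1]$ \emph{slowly varying} if, for each $h\in\Ga$, $F(h\ga)-F(\ga)\to0$ as $\ga\to\infty$.

\begin{theorem}\label{renewal}
Let $x\in X$ have infinite orbit and let $F$ be slowly varying. Every sequence $T\to\infty$ has a subsequence along which
\[
\sum_\ga\cG(\ga)F(\ga)\,f\big(\ell(\ga)-T,\xi^+_\ga,\ga x\big)\longrightarrow\iota\iiint f(t,\xi,y)\,dm_\xi(y)\,d\nu(\xi)\,dt
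\]
for some constant $\iota\ge0$ and all bounded continuous $f$ that vanish for large $|t|$.
\end{theorem}

A limit of these measures is a family indexed by time, and the walk carries each member to members at other times. So a classification of stationary measures would only describe averages over time. We show instead that each member is invariant under unipotent elements, and then apply Ratner's theorems. The invariance comes from the exponential drift of Benoist--Quint \cite{BQ1,BQ2}, which was adapted to $X_{2,3}$ in \cite{SS}. As in Ratner's work on joinings and in \cite{MO}, we compare limits of averages under commuting maps. Lemmata \ref{angles} and \ref{pairs} replace the local limit theorem of \cite{BQ2} and handle unbounded steps.

\subsection{Expanding property of random products}

Let $B=\Ga^{\mathbb N}$ and $\beta=\mu^{\otimes\mathbb N}$. Let $\theta$ be the shift, and $g_n=b_1\cdots b_n$. We use the following facts from \cite[Chapters 10, 13, 14]{BQ}.
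\begin{itemize}
\item[(F1)] There is $\lambda$ in the open Weyl chamber such that $\mu^n\{|\kappa(g)-n\lambda|>\e n\}\ll e^{-cn}$ for each $\e>0$. The variables $(\kappa(g_n)-n\lambda)/\sqrt n$ are tight.
\item[(F2)] Fix an irreducible representation $W$ and $\e>0$. Uniformly in $h\in G$ and $v\in W\setminus0$,
\[
\mu^n\{g:|hgv|\le e^{-\e n}\|h\|\|g\||v|\}\ll e^{-cn}.
\]
\item[(F3)] Almost surely $\xi^+_{g_n}$ converges to a flag $\xi(b)=b_1\xi(\theta b)$. Its law $\nu$ gives no mass to proper subvarieties. Uniformly in $g$, $\nu\{\xi:|\sigma(g,\xi)-\kappa(g)|>L\}\ll e^{-cL}$.
\end{itemize}
For proximal $W$, (F2) is the large deviation estimate for matrix coefficients. The general case reduces to this one. Indeed, the squared norm of the projection to the highest weight space generates an irreducible proximal submodule of $\operatorname{Sym}^2W^*$. Evaluation maps $W$ to the dual of this submodule. That map is equivariant, quadratic and vanishes only at $0$, so its norm is $\asymp|v|^2$.

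Put $\xi_n=\xi(\theta^nb)$. For fixed $p\in G/Q$ and $h\in G$, it follows that almost surely
\begin{equation}\label{as}
g_np\to\xi(b)Q,\qquad \kappa(hg_n)-\kappa(g_n)\to\sigma(h,\xi(b)),\qquad \sigma(g_n,\xi_n)/n\to\lambda .
\end{equation}

Write $X=G\times_QS/\La$, with base point $x_0$. In case (A), $S=Q=G$. In case (B), $S=\{s\in\GL(k,\R):|\det s|=1\}$ and $\La=\GL(k,\Z)$, and $Q\to S$ is rescaled restriction to $\R^k$. The fibre over $p$ is homogeneous under a copy $S_p$ of $S$, with Lie algebra $\fs_p$. Each $g\in G$ induces an isomorphism $S_p\to S_{gp}$. Representations of $S$ define $G$-vector bundles over $G/Q$, to which we give $K$-invariant norms. We give $X$ the quotient of a right invariant, left $K$-invariant metric on $G$. Let $\chi\in\mathfrak a^*$ be the highest restricted root of $S$, and $\fu\subset\fs$ its root space. Then $\chi(\lambda)>0$.

\begin{lemma}\label{expand}
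\emph{(a)} There are an irreducible representation $W$ of $G$ and linear embeddings $T_yX\to W$, $v\mapsto\tilde v$, with $|\tilde v|\asymp|v|$. They commute with $G$ up to a scalar depending only on $g$ and $\pi(y)$. They send $\fu\subset T_{x_0}X$ onto the highest weight space.

\emph{(b)} Let $v\ne0$ lie in $TX$, or in the bundle defined by a fixed representation of $S$ without $S^\circ$-invariant vectors. Uniformly in $v$, we have $\mu^n\{|gv|\le e^{cn}|v|\}\ll e^{-cn}$. Consequently, for each small $s>0$, $\int|gv|^{-s}d\mu^n(g)\ll e^{-cn}|v|^{-s}$.
\end{lemma}

\begin{proof}
In case (A), take $W=\operatorname{Lie}G$, and apply (F1) and (F2).

In case (B), let $y$ span the plane $p$. Then $T_yX=\operatorname{Hom}(p,\R^d)/\R\,\mathrm{id}$, and $\operatorname{Hom}(p,\R^d)\otimes\wedge^kp=\R^d\otimes\wedge^{k-1}p$. Since $k\ge2$, the antisymmetric tensors in the last space form the line $\wedge^kp$, which corresponds to $\R\,\mathrm{id}$. So $T_yX\otimes\wedge^kp$ embeds in
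\[
W=(\R^d\otimes\wedge^{k-1}\R^d)/\wedge^k\R^d,
\]
which is irreducible. The matrix unit $E_{1k}$ maps to $\pm e_1\otimes e_1\wedge\dots\wedge e_{k-1}$. This proves (a). We have $|gv|\asymp|g\tilde v|/|\det(g|_p)|$, so by (F1) and (F2) tangent vectors grow at the rate $\lambda_1-\lambda_k>0$.

A nontrivial irreducible representation of $\SL(p)$ is a Schur module $\mathbb S_a(p)\subset\mathbb S_a(\R^d)$, with $a_1\ge\dots\ge a_k$ not all equal. The action on the bundle is the action on $\mathbb S_a(\R^d)$ divided by $|\det(g|_p)|^{|a|/k}$. The growth rate is thus $\sum a_i\lambda_i-\frac{|a|}k\sum_{i\le k}\lambda_i$, which is positive by Chebyshev's sum inequality. The moment bound follows from Cauchy--Schwarz.
\end{proof}

\subsection{The non-escape of mass}

\begin{lemma}\label{window}
Uniformly in $T$, the number of $n$ with $\ell(g_n)\in[T,T+1]$ has bounded second moment. In particular $\cG\{\ell\in[T,T+L]\}\ll L$ for $L\ge1$. The probability that $\ell(g_n)<T$ and $\ell(g_{n+1})>T+L$ for some $n$ is $\ll e^{-cL}$.
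\end{lemma}

\begin{proof}
By (F1) and (F2), $\mu^j\{g:\ell(hg)\le\ell(h)+1\}\ll e^{-cj}$ uniformly in $h$. So after any visit to $[T,T+1]$, the expected number of further visits is bounded. This gives the first claim. The last probability is at most $\sum_{j\ge0}\cG\{\ell\in[T-j-1,T-j]\}\,\mu\{\ell>L+j\}$.
\end{proof}

Write $\mu u(y)=\int u(gy)\,d\mu(g)$. Call $u\ge1$ a \emph{Margulis function} if $\mu u\le Cu$ and $\mu^{n_0}u\le u/2+C$ for some $n_0$. Then $\mu^nu\ll e^{-cn}u+1$ for all $n$.

\begin{lemma}\label{margulis}
There is a proper continuous Margulis function $u_0$ on $X$. Every $y\in X$ can be written $y=hx_0$ with $\ell(h)\ll1+\log u_0(y)$. For suitable $s,C_1>0$,
\[
u(y,y')=\ds(y,y')^{-s}+C_1u_0(y)
\]
is a Margulis function on $X\times X$.
\end{lemma}

\begin{proof}
In case (A), $u_0$ is the function of Eskin--Margulis \cite{EM}. In case (B) we follow \cite{EMM}. Normalize $y$ to have covolume one, and let $\alpha_i(y)^{-1}$ be the least covolume of a rank $i$ subgroup, attained at $\Delta_i$. Submodularity of covolume gives, for $0<i<k$,
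\[
\alpha_i(gy)\le\max\Big\{\operatorname{covol}(g\Delta_i)^{-1},\ e^{C\ell(g)}\max_{j\ge1}\sqrt{\alpha_{i-j}(y)\alpha_{i+j}(y)}\Big\},
\]
where $g\Delta_i$ is measured in the normalization of $gy$. Put $u_0=\sum_{i=0}^k\e^{i(k-i)}\alpha_i^s$. Then $\e^{i(k-i)}(\alpha_{i-j}\alpha_{i+j})^{s/2}\le\e u_0$. Lemma \ref{expand}(b) gives $\mu^nu_0\le(\frac14+C_n\e)u_0+2$ for large $n$. We take $\e$ small.

Let $n\asymp1+\log u_0(y)$ be large enough. With positive $\mu^n$-probability, $gy$ lies in a fixed compact set and $\ell(g)\ll n$. This proves the second claim. In particular, the injectivity radius at $y$ is $\gg u_0(y)^{-C}$.

The derivatives of order at most two of $g^{\pm1}$ on $X$ are $\ll e^{C\ell(g)}$. Let $v\in T_yX$ point towards $y'$ and have length $\ds(y,y')$. If $|v|\le ce^{-C\ell(g)}u_0(y)^{-C}$, then $\ds(gy,gy')\ge|gv|/2$. Otherwise $\ds(gy,gy')\gg e^{-C'\ell(g)}u_0(y)^{-C}$. For small $s$ and large $n$, Lemma \ref{expand}(b) thus gives $\mu^n\ds^{-s}\le\frac14\ds^{-s}+C_nu_0$. We may assume $\mu^nu_0\le u_0/4+C$, and we take $C_1=4C_n$.
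\end{proof}

\begin{lemma}\label{recur}
Let $u$ be a Margulis function on a $\Ga$-space. For $T\ge0$ and $\rho\ge1$,
\[
\cG\{g:\ell(g)\in[T,T+1],\ u(gy)>\rho\}\ll\rho^{-c}+e^{-cT}u(y).
\]
\end{lemma}

\begin{proof}
Consider the chain $y_n=a_n\cdots a_1y$, where the $a_i$ are independent with law $\mu$. Let $Y=\{u\le C_0\}$ with $C_0$ large. We may assume $\rho>C_0$. The probability of avoiding $Y$ at times $1,\dots,j$ is $\ll e^{-cj}u(y)$. Paths that never visit $Y$ therefore contribute
\[
\ll\sum_n\min\big(e^{-cn}u(y),\,e^{Cn-cT}\big)\ll e^{-c'T}u(y).
\]
Split each other path at its last visit to $Y$. Suppose that $j$ steps follow, and that the sum of $\ell(a)+\ell(a^{-1})$ over these steps lies in $[i,i+1)$. At the last visit, $\ell$ then lies in $[T-i-1,T+i+2]$. By Lemma \ref{window} and the Markov property, these paths contribute
\[
\ll\sum_{i,j}(i+1)\min\big(e^{-cj},\,\rho^{-1},\,e^{Cj-ci}\big)\ll\rho^{-c'}.\qedhere
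\]
\end{proof}

\subsection{The limit measures and their dimension}

Define random measures on $\R\times X$ by
\[
\eta^T_b=\sum_{n\ge0}F(g_n)\,\delta_{(\ell(g_n)-T,\ g_nx)} .
\]
For $f\in C_c(\R\times X)$, the functions $b\mapsto\eta^T_b(f)$ are bounded in $L^2(\beta)$, by Lemma \ref{window}. Pass to a subsequence along which they all converge weakly. The limits are given by a random Radon measure $\eta_b$. By Lemma \ref{recur} for $u_0$, no mass escapes in the $X$ direction. Put $\bar\eta=\int\eta_b\,d\beta$. Uniformly over unit intervals $I$,
\begin{equation}\label{tight}
\bar\eta(I\times\{u_0>\rho\})\ll\rho^{-c}.
\end{equation}

\begin{lemma}\label{limit}
Almost surely, $\eta_b$ is carried by $\R\times\pi^{-1}(\xi(b)Q)$, and it is the image of $\eta_{\theta b}$ under $(t,y)\mapsto(t+\sigma_\psi(b_1,\xi_1),b_1y)$. Its marginal on $\R$ is $\iota\,dt$, for a constant $\iota\ge0$.
\end{lemma}

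\begin{proof}
By \eqref{as} and the slow variation of $F$, the first two claims hold for $\eta^T_b$ up to errors that tend to zero almost surely. The $L^2$ bound makes these errors tend to zero in $L^1$. To pass to the weak limit, fix $b_1$ and approximate $\sigma_\psi(b_1,\xi_1)$ uniformly by simple functions.

For the marginal $\Theta(b)$ we use a Choquet--Deny argument. The closed group $\mathcal P$ of periods of $\Theta(b)$ is shift invariant, hence almost surely constant. Fix a loxodromic $a\in\Ga$. Let $b^{(n)}$ be obtained from $b$ by inserting $a$ after the $n$-th letter. The law of $b^{(n)}$ is at most $\beta/\mu(a)$, and $b^{(n)}\to b$. By Lusin's theorem, $\Theta(b^{(n)})\to\Theta(b)$ in probability.

On the other hand, $\Theta(b^{(n)})$ is the translate of $\Theta(b)$ by
\[
t_n=\sigma_\psi(g_na,\xi_n)-\sigma_\psi(g_n,\xi_n).
\]
So every limit law of $t_n$ is carried by $\mathcal P$. Now $t_n$ converges in law to $\sum_ic_i\log|l_i(\tau_i(a)v_i)/l_i(v_i)|$. Here $(v_i)$ are the highest weight vectors of a $\nu$-random flag, and $(l_i)$ are independent of them and come from the stationary measure of the transposed walk. The support of this pair contains the attracting data of $a$ and of its transpose. At that point the sum is continuous, and its value is $\psi$ of the Jordan projection of $a$.

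By Benoist's theorem \cite{Ben}, these Jordan projections generate a dense subgroup of $\mathfrak a$. Hence $\mathcal P=\R$ and $\Theta(b)=\iota(b)\,dt$. The function $\iota$ is shift invariant, so it is constant.
\end{proof}

If $\iota=0$, Theorem \ref{renewal} holds trivially. We assume $\iota>0$ from now on.

\begin{lemma}\label{atoms}
As $\rho\to0$, $\bar\eta(I\times B(y,\rho))\to0$ uniformly over unit intervals $I$ and $y\in X$.
\end{lemma}

\begin{proof}
In case (B), $\bar\eta$ projects to the product of $\iota\,dt$ with an atomless measure on $G/Q$, and the claim follows.

In case (A), put $\alpha(y)=\lim_{\rho\to0}\sup_I\bar\eta(I\times B(y,\rho))$. This function is bounded and upper semicontinuous. By \eqref{tight} and compactness, it suffices to show that $\alpha\equiv0$. For $O\subset X$, Lemma \ref{limit} gives
\begin{equation}\label{back}
\bar\eta(I\times O)=\sum_h\mu^n(h)\int\eta_b\big((I-\sigma_\psi(h,\xi(b)))\times h^{-1}O\big)\,d\beta(b).
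\end{equation}

Suppose first that the stabilizer of $y$ in $\Ga$ is central, which holds for Haar almost every $y$. The $h$ with $\ell(h)>Cn$ contribute $O(e^{-cn})$ to \eqref{back}. For a small neighbourhood $O$ of $y$, the remaining sets $h^{-1}O$ have bounded multiplicity. So $\alpha(y)\ll n\max_h\mu^n(h)+e^{-cn}$. This tends to $0$ because $\Ga$ is nonamenable.

Next let $y$ have infinite orbit. By (F3), $\sigma_\psi(h,\xi(b))\in[\ell(h)-L,\ell(h)]$ outside a set of $b$ of measure $O(e^{-cL})$. So \eqref{back} gives
\[
\alpha(y)\ll e^{-cL}+L\int\alpha(h^{-1}y)\,d\mu^n(h).
\]
The law of $h^{-1}y$ converges to the Haar measure by \cite[Theorem 1.1]{BH}. (The Ces\`aro version of \cite{BQ3,BdS} would suffice.) Since $\alpha$ is upper semicontinuous and vanishes almost everywhere, the integral tends to $0$. Letting $L\to\infty$ gives $\alpha(y)=0$.

Finally let $\Ga y$ be finite. If $gx\in B(y,\rho)$, then $\ds(gx,gy')<\rho$ for some $y'\in\Ga y$. Apply Lemma \ref{recur} to the finitely many pairs $(x,y')$, none of which is on the diagonal, and let $T\to\infty$. This gives $\bar\eta(I\times B(y,\rho))\ll_y\rho^c$.
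\end{proof}

Fix $\varphi\in C_c(\R)$ with $\varphi\ge0$ and $\int\varphi=1$. Define probability measures on the fibre over $\xi(b)Q$ by
\[
\eta_{b,t}(f)=\iota^{-1}\int\varphi(t'-t)f(y)\,d\eta_b(t',y).
\]
They are continuous in $t$, and they satisfy
\begin{equation}\label{equiv}
\eta_{b,t}=(g_n)_*\,\eta_{\theta^nb,\ t-\sigma_\psi(g_n,\xi_n)} .
\end{equation}
Since $\varphi$ is arbitrary and $\xi^+_{g_n}\to\xi(b)$, Theorem \ref{renewal} reduces to the following claim:
\begin{equation}\label{goal}
\text{the conditional expectation of }\eta_{b,0}\text{ given }\xi(b)\text{ is }m_{\xi(b)} .
\end{equation}

\begin{lemma}\label{dim}
Uniformly in $t$, $\int\eta_{b,t}\otimes\eta_{b,t}\{\ds<\rho\}\,d\beta(b)\ll\rho^c$.
\end{lemma}

\begin{proof}
Stop the walk when $\ell(g_n)$ first reaches a level $T$, and let $g$ be its position. The conditional expectation of $\eta_{b,t}$ given the stopped walk is
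\[
\eta'=g_*\int\eta_{b',\,t-\sigma_\psi(g,\xi(b'))}\,d\beta(b').
\]
By martingale convergence, $\eta'\to\eta_{b,t}$ almost surely as $T\to\infty$.

Let $L\ge1$. By Lemma \ref{window}, $\ell(g)\le T+L$ outside probability $O(e^{-cL})$. In that event, (F3) shows that $\eta'\le Cg_*\eta''$ up to a measure of mass $O(e^{-cL})$. Here $\eta''=\bar\eta(I'\times\cdot)$, where $I'$ is a nonrandom interval of length $O(L)$ centred at $t-T$. The law of $g$ is at most $\cG$. By Lemmata \ref{window} and \ref{recur}, the expectation of $\eta'\otimes\eta'\{\ds<\rho\}$ is therefore
\[
\ll e^{-cL}+L\iint\Big(\rho^c+\min\big(1,e^{-cT}u(y,y')\big)\Big)\,d\eta''(y)\,d\eta''(y').
\]
By Lemma \ref{atoms} and \eqref{tight}, the integral of the minimum tends to $0$ as $T\to\infty$. Fatou's lemma leaves the bound $e^{-cL}+L^3\rho^c$. Take $L=1+|\log\rho|$.
\end{proof}

\subsection{Unipotent invariance}

For $\om=\mathsf kaN\in G/N$ put $z(\om)=\log a$, so that $z(g\om)=z(\om)+\sigma(g,\om P)$. The fibres of $G/N\to G/P$ carry the Haar measure $d\om$ of $MA$, and $G$ preserves it. Since $N$ fixes $\fu$ pointwise, $\om$ transports $w\in\fu$ to a vector $\om w\in\fs_{\om Q}$, of norm $e^{\chi(z(\om))}|w|$. Let
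\[
\Omega=\{p=(b,\om,y):\ \om P=\xi(b),\ \pi(y)=\om Q\},\qquad d\mathbf m=d\beta(b)\,d\om\,d\eta_{b,\psi(z(\om))}(y).
\]
Put $\theta^np=(\theta^nb,\om_n,y_n)$, where $\om_n=g_n^{-1}\om$ and $y_n=g_n^{-1}y$. For a word $a\in\Ga^n$, which we also use to denote its product, put $ap=(ab,a\om,ay)$. By \eqref{equiv},
\begin{equation}\label{markov}
(a,p)\mapsto ap\quad\text{sends}\quad\mu^{\otimes n}\otimes\mathbf m\quad\text{to}\quad\mathbf m .
\end{equation}

Let $\PP$ be the normalized restriction of $\mathbf m$ to $\{|z(\om)|\le1\}$. By \eqref{markov}, its conditional law given $\theta^np$ is the law $\PP_{n,p}$ of $a\theta^np$, where $a$ has law $\mu^{\otimes n}$ conditioned on $|z(a\om_n)|\le1$. This law of $a$ depends only on $(\theta^nb,\om_n)$, and not on $y$. The next lemma shows that the conditioning has only a polynomial cost.

\begin{lemma}\label{angles}
Let $1\le L\le n$, and let $E(p)\subset\Ga^n$ depend measurably on $p$. Suppose that $\mu^{\otimes L}\{a'':a'a''\in E(p)\}\le\e$ for all $p$ and all $a'\in\Ga^{n-L}$. Then
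\[
\PP\{(b_1,\dots,b_n)\in E(\theta^np)\}\ll L^r\e+e^{-cL}.
\]
\end{lemma}

\begin{proof}
By the cocycle relation, (F1) and (F3), we have $|\sigma(g_n,\xi_n)-\kappa(g_{n-L})|\le CL$ outside probability $O(e^{-cL})$. On this event, $z(\om_n)$ lies within $CL+1$ of $-\kappa(a')$, where $a'=(b_1,\dots,b_{n-L})$. For fixed $a'$, this confines $\theta^np$ to a set of $\mathbf m$-measure $O(L^r)$. Now apply \eqref{markov} and integrate over $a''$ first.
\end{proof}

Let $W$ be as in Lemma \ref{expand}. Call a time $n\ge L$ \emph{$L$-regular} for $(b,\om)$ if, for the above law of $a$, each of the following events has probability at most $1/10$:
\begin{itemize}
\item $|av|<e^{-L}\|a\||v|$, for each fixed $v\in W$;
\item some simple root is at most $\sqrt n$ on $\kappa(a)$.
\end{itemize}
When the first condition fails, it fails for some $v$ in a fixed countable dense set. So we can choose such a $v$ as a measurable function of $\theta^np$. Lemma \ref{angles}, (F2) and (F1) then give
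\begin{equation}\label{regular}
\limsup_{n\to\infty}\PP\{n\text{ is not $L$-regular}\}\ll L^re^{-cL}.
\end{equation}

Put $\varrho_n=e^{\chi(z(\om_n))}$. For $s,s'\in S_{\om Q}$, let
\[
\ds_n(s,s')=\varrho_n^{-1}\ds(g_n^{-1}sg_n,\ g_n^{-1}s'g_n),
\]
where on the right we use the right invariant metric of $S_{\om_nQ}$. There is $C_2$ such that $\ds_{n+1}\le e^{C_2(1+\ell(b_{n+1}))}\ds_n$.

\begin{lemma}\label{pairs}
For $\PP$-almost every $(b,\om)$ there is $L$ with the following property. Let $\e\in(0,1)$, and let $y$ lie in the fibre. Let $E\subset S_{\om Q}$ be a bounded Borel set with $\eta_{b,\psi(z(\om))}(Ey)>0$. Then there are arbitrarily large $L$-regular times $n$ for which some $s,s'\in E$ satisfy
\[
\e\,e^{-C_2(1+L)}\le\ds_n(s,s')\le\e .
\]
\end{lemma}

\begin{proof}
Write $\eta^{(n)}=\eta_{\theta^nb,\psi(z(\om_n))}$. By \eqref{as}, almost surely $\varrho_n\le e^{-cn}$ and $|z(\om_n)|\le Cn$ for large $n$. The law of $\theta^np$ is at most $C\mathbf m$, and $\mathbf m\{|z|\le Cn\}\ll n^r$. So Lemma \ref{dim} and the Borel--Cantelli lemma give a constant $c_0>0$ such that, almost surely, for large $n$,
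\begin{equation}\label{small}
\eta^{(n)}\otimes\eta^{(n)}\{\ds\le C\varrho_n\}\le e^{-c_0n}.
\end{equation}

Call $n$ \emph{bad} if it is not $L$-regular or if $\ell(b_{n+1})>L$. By \eqref{regular}, Cauchy--Schwarz and Fatou's lemma, the expectation of
\begin{equation}\label{bad}
\liminf_{n\to\infty}\frac1n\sum_{j<n,\ j\text{ bad}}\big(1+\ell(b_{j+1})\big)
\end{equation}
tends to $0$ as $L\to\infty$. So almost surely some $L$ makes \eqref{bad} smaller than a prescribed constant, which we fix below.

Suppose the conclusion fails for this $L$ and some $\e,y,E$. Let $\mathcal N_n$ be the least number of sets of $\ds_n$-diameter at most $\e$ that cover $E$. Let $n$ be large and not bad. Then a subset of $E$ of $\ds_n$-diameter at most $\e$ has $\ds_n$-diameter at most $\e e^{-C_2(1+L)}$. Its $\ds_{n+1}$-diameter is thus at most $\e$, and $\mathcal N_{n+1}\le\mathcal N_n$.

For every large $n$ we have $\varrho_{n+1}e^{C_2(1+\ell(b_{n+1}))}\le1$, because $\ell(b_n)=o(n)$. A volume count in the unit ball of $S$ then gives $\mathcal N_{n+1}\le e^{C_3(1+\ell(b_{n+1}))}\mathcal N_n$. If \eqref{bad} is less than $c_0/(2C_3)$, it follows that $\mathcal N_n\le e^{c_0n/2}$ for infinitely many $n$.

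The set $g_n^{-1}Ey$ is covered by $\mathcal N_n$ sets of diameter $O(\varrho_n)$. By \eqref{equiv}, \eqref{small} and Cauchy--Schwarz, the square of the measure of $Ey$ is at most $\mathcal N_ne^{-c_0n}$. So this measure is zero, a contradiction.
\end{proof}

Let $\mathcal Y=\{(\om,y)\in G/N\times X:\pi(y)=\om Q\}$, and let $\mathsf e_n(p)$ be the image of $\PP_{n,p}$ in $\mathcal Y$. By reverse martingale convergence, $\mathsf e_n(p)$ converges almost surely to a probability measure $\mathsf e(p)$. This is the conditional law of $(\om,y)$ given the tail $\sigma$-algebra. Let $\Omega_0$ be the set of all $p$ with $|z(\om)|\le1$ for which $\mathsf e_n(p)$ converges to a probability measure. If $\theta^np=\theta^np'$ for some $n$, then $\mathsf e(p)=\mathsf e(p')$.

For $w\in\fu$ put $\mathsf U_w(\om,y)=(\om,\exp(\om w)y)$. This defines an action of $\fu$ on $\mathcal Y$, and hence on $\Omega$, which commutes with $G$. Since the law of $a$ does not depend on $y$,
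\begin{equation}\label{commute}
\mathsf e(\mathsf U_wp)=(\mathsf U_w)_*\mathsf e(p)\qquad\text{for all }p\in\Omega_0,\ w\in\fu .
\end{equation}

\begin{proposition}\label{drift}
For $\PP$-almost every $p$, the identity component $\fu(p)$ of the stabilizer of $\mathsf e(p)$ in $\fu$ is nonzero.
\end{proposition}

\begin{proof}
Give $\Omega$ the topology of $B\times\mathcal Y$. Choose a compact set $\cK\subset\Omega_0$, of measure close to one, on which $\mathsf e$ is continuous. Put
\[
\cK'=\{p\in\cK:\ \PP_{n,p}(\cK)\ge9/10\text{ for all }n\}.
\]
By Doob's inequality, $\cK'$ also has measure close to one.

Take a typical $p=(b,\om,y)\in\cK'$, with $L$ as in Lemma \ref{pairs}, and fix $\e\in(0,1)$. Apply that lemma to the set of $s$ within distance $1/j$ of the identity for which $(b,\om,sy)\in\cK'$. We obtain points $p_j,p_j'\in\cK'$ over $(b,\om)$, both tending to $p$, and $L$-regular times $n=n_j\to\infty$. The $X$-coordinates of $\theta^np_j$ and $\theta^np_j'$ differ by $\exp(v_j)$, where $v_j\in\fs_{\om_nQ}$ and $|v_j|\asymp_L\e\varrho_n$.

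Fix $w_0\in\fu\setminus0$ and put $w_j=\om_nw_0$. We exclude five events, each of probability at most $1/10$. There remains a word $a=a_j$ with $|z(a\om_n)|\le1$ such that:
\begin{itemize}
\item $q_j=a\theta^np_j$ and $q_j'=a\theta^np_j'$ lie in $\cK$;
\item $|a\tilde v_j|\ge e^{-L}\|a\||\tilde v_j|$ and $|a\tilde w_j|\ge e^{-L}\|a\||\tilde w_j|$;
\item all simple roots exceed $\sqrt n$ on $\kappa(a)$.
\end{itemize}
The $X$-coordinates of $q_j$ and $q_j'$ differ by $\exp(av_j)$. By Lemma \ref{expand}(a),
\[
\frac{|av_j|}{|v_j|}\asymp_L\frac{|aw_j|}{|w_j|}=e^{\chi(z(a\om_n))}\varrho_n^{-1},\qquad\text{so}\qquad|av_j|\asymp_L\e .
\]

Let $W^+_a$ be the highest weight space attached to the flag $\xi^+_a$. The direction of $a\tilde v_j$ is within $O_L(e^{-\sqrt n})$ of $W^+_a$. The same holds for every direction in the image of $a\om_n\fu$, because $a$ acts conformally on $\om_n\fu$. That image has the same dimension as $W_a^+$. Hence the distance from $av_j$ to $a\om_n\fu$ tends to $0$.

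Along a subsequence, therefore, $q_j\to q\in\cK$ and $q_j'\to\mathsf U_wq\in\cK$, with $|w|\asymp_L\e$. We have $\mathsf e(q_j)=\mathsf e(p_j)$ and $\mathsf e(q'_j)=\mathsf e(p'_j)$. By continuity, $\mathsf e(q)=\mathsf e(p)=\mathsf e(\mathsf U_wq)$. By \eqref{commute}, $w$ stabilizes $\mathsf e(p)$. As $\e$ is arbitrary, the stabilizer is a nondiscrete closed subgroup of $\fu$.
\end{proof}

\subsection{Zero measure for the singular set}

By Ratner's theorem \cite{Rat2}, the closure of $\exp(\om\fu(p))y$ is a finite volume orbit of a connected subgroup $Z_p\le S_{\om Q}$. Write $y=hx_0$. Then $h^{-1}Z_ph$ is a subgroup $Z\le S$, well defined up to conjugation by $\La$. We call it the \emph{type} of $p$. There are countably many types. For each of them, and each nonzero $\mathbf v_Z\in\wedge^{\dim Z}\operatorname{Lie}Z$, the orbit $\La\mathbf v_Z$ is discrete \cite[Proposition 2.1 and Theorem 3.4]{DM}.

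\begin{lemma}\label{singular}
Almost surely the type is $S^\circ$.
\end{lemma}

\begin{proof}
Suppose that a type $Z\ne S^\circ$ has positive probability. By Proposition \ref{drift}, $Z$ is nontrivial, so it is not normal. Let $\Pi$ be the equivariant projection of $\wedge^{\dim Z}\fs$ that kills the $S^\circ$-invariant vectors. The invariant component is bounded on the discrete set $\La\mathbf v_Z$, and $\Pi$ does not vanish on this set. Hence $|\Pi|$ is bounded below on $\La\mathbf v_Z$.

For $p$ of type $Z$, let $\pm\mathbf v(p)\in\wedge^{\dim Z}\operatorname{Lie}Z_p$ be the multivector whose volume equals that of $Z_py$. We normalize $\mathbf v_Z$ in the same way. The subspace $\fu(p)$ is a function of $\theta^np$. Hence so are the type and $\mathbf v_n=\pm g_n^{-1}\mathbf v(p)$. If $y_n=hx_0$, then $\mathbf v_n\in\pm h\La\mathbf v_Z$.

By \eqref{tight} and \eqref{markov},
\[
\PP\{u_0(y_n)>e^{\sqrt n}\}\le\PP\{|z(\om_n)|>Cn\}+O(n^re^{-c\sqrt n})\to0 .
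\]
So by Lemma \ref{margulis}, $|\Pi\mathbf v_n|\ge e^{-C\sqrt n}$ outside a set of probability $o(1)$. Now apply Lemma \ref{angles}, with $L=n$, and Lemma \ref{expand}(b). Outside a set of probability $o(1)$ we get
\[
|\Pi\mathbf v(p)|=|g_n\Pi\mathbf v_n|\ge e^{cn-C\sqrt n}.
\]
The left side does not depend on $n$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{renewal}]
Fix a typical $p$, and disintegrate $\mathsf e(p)$ over $\om$. The conditional measures are invariant under the unipotent group $\exp(\om\fu(p))$. The subspace $\fu(p)$ is tail measurable. So by Lemma \ref{singular}, almost every orbit of this group is dense in the fibre. By Ratner's measure classification \cite{Rat1}, the conditional measures are then $m_{\om Q}$.

Averaging over $p$, we find that under $\PP$ the law of $y$ given $\om$ is $m_{\om Q}$. This is \eqref{goal} with $\eta_{b,t}$ in place of $\eta_{b,0}$, for almost every small $t$. By continuity it holds at $t=0$.
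\end{proof}

\section{Proof of Theorems \ref{main} and \ref{riem}: the limiting measure}\label{sec:final}

For $\mu$ as in Proposition \ref{green}, the counting measure on $\Ga\setminus\{e\}$ is $\e_0^{-1}e^{\delta\ell}\cG$. By Lemma \ref{window}, the elements with $\ell\le T-L$ number $O(e^{\delta(T-L)})$. So we may apply Theorem \ref{renewal} to test functions containing the factor $e^{\delta t}$ that are bounded and vanish for large positive $t$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\psi$ be the highest weight of $\tau$, and let $\|\cdot\|$ now denote the given norm. For $\xi\in G/P$, let $\pm v_\xi$ be its unit highest weight vector in $V$. By (D), as $\ga\to\infty$,
\[
\tau(\ga)=e^{\ell(\ga)}\big(v_{\xi^+_\ga}\otimes l_\ga+o(1)\big),
\]
where $l_\ga$ is a unit covector. Continuous functions of $\pm l_\ga$ with values in $[0,1]$ are slowly varying. Apply Theorem \ref{renewal} to a countable dense family of them. Along a subsequence of any given sequence,
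\[
\sum_\ga\cG(\ga)\,\delta_{(\ell(\ga)-T,\ \pm l_\ga,\ \xi^+_\ga,\ \ga x)}\longrightarrow dt\otimes\nu'\otimes\int\delta_\xi\otimes m_\xi\,d\nu(\xi),
\]
for some finite measure $\nu'$ on the projective space of $V^*$. By Lemma \ref{window}, $\nu'\neq0$.

Transposition preserves $\ell$, and it sends $\cG$ to the Green function of the transposed walk. Apply Lemma \ref{limit}, which does not use the hypothesis on $x$, to that walk with $F=1$. It shows that $\nu'$ is a multiple of the stationary measure $\nu^*$ of the transposed walk.

In the limit, the condition $\|\tau(\ga)\|\le e^T$ becomes $t\le-\log\|v_\xi\otimes l\|$. The boundary of this region has measure zero. Integrating $e^{\delta t}$ over the region, we obtain along the subsequence
\begin{equation}\label{density}
e^{-\delta T}\sum_{\ga\in\Ga_{e^T}}f(\ga x)\longrightarrow c'\int\Psi(\xi)\,m_\xi(f)\,d\nu(\xi),\qquad\Psi(\xi)=\int\|v_\xi\otimes l\|^{-\delta}\,d\nu^*(l),
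\end{equation}
where $c'>0$ does not depend on $f$. Divide by the same formula for $f=1$. The quotient depends neither on the subsequence nor on $x$. This proves \eqref{eq:main}, with $\nu_\Ga$ the normalized image of $\Psi\nu$ in $G/Q$.
\end{proof}

The counting measure is left invariant. Hence its limit $e^{\delta t}dt\otimes\nu$ is invariant under $(t,\xi)\mapsto(t+\sigma_\psi(\ga,\xi),\ga\xi)$. This says that $\nu$ is a Patterson--Sullivan measure.

\begin{proof}[Proof of Theorem \ref{riem}]
Take $K$ to be the stabilizer of $o$, so that $\ds(o,\ga o)=|\kappa(\ga)|$. The group $\Ga$ is admissible for every nonzero dominant form $\psi$, and the exponent $\delta(\psi)$ is continuous in $\psi$. Choose a dominant $\psi$ of norm one that minimizes it. Let $\mu$ be given by Proposition \ref{green}, with Lyapunov vector $\lambda$.

We claim that $\psi$ equals $\psi'=\langle\lambda/|\lambda|,\cdot\rangle$. If not, then $\psi'(\lambda)>\psi(\lambda)$. For small $s>0$, the form $\psi_s=(1-s)\psi+s\psi'$ is dominant and has norm less than one. By (F1) and Cauchy--Schwarz,
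\[
\sum_\ga e^{-\delta\psi_s(\kappa(\ga))}\ll\sum_n\int e^{-s\delta(\psi'-\psi)(\kappa(g))}\,d\mu^n(g)<\infty .
\]
So $\delta(\psi_s/|\psi_s|)<\delta$, which contradicts the choice of $\psi$.

Put $\Delta(\ga)=|\kappa(\ga)|-\ell(\ga)\ge0$. If $\ga\to\infty$ with $\Delta(\ga)$ bounded, then the direction of $\kappa(\ga)$ tends to that of $\lambda$, where the gradient of $|\cdot|-\psi$ vanishes. Also $|\kappa(h\ga)-\kappa(\ga)|\le|\kappa(h)|$. So compactly supported continuous functions of $\Delta$ with values in $[0,1]$ are slowly varying. By Theorem \ref{renewal}, along subsequences,
\[
\sum_\ga\cG(\ga)\,\delta_{(\ell(\ga)-T,\ \Delta(\ga),\ \ga x)}\longrightarrow dt\otimes\nu'\otimes\int m_\xi\,d\nu(\xi),
\]
for some finite measure $\nu'$ on $[0,\infty)$.

To see that $\nu'\ne0$, let $n_\pm$ be the integer parts of $T/|\lambda|\pm C\sqrt T$. Take $C$ and $L$ large. By (F1), the law of large numbers and Lemma \ref{window}, the following hold together with probability at least $1/2$:
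\begin{itemize}
\item $\ell(g_{n_-})<T<\ell(g_{n_+})$;
\item $\kappa(g_n)=n_-\lambda+O(\sqrt T)$ for all $n_-\le n\le n_+$;
\item no step jumps over $[T,T+L]$.
\end{itemize}
Then some $g_n$ has $\ell(g_n)\in[T,T+L]$ and $\Delta(g_n)=O(1)$. Hence $\nu'\neq0$.

The Riemannian ball is the region $t+\Delta\le0$. Therefore
\[
e^{-\delta T}\sum_{\ga\in\Ga_T}f(\ga x)\longrightarrow\frac1{\e_0\delta}\int e^{-\delta\Delta}\,d\nu'(\Delta)\int m_\xi(f)\,d\nu(\xi).
\]
Dividing by the case $f=1$ gives the theorem, with $\nu_\Ga$ the image of $\nu$.
\end{proof}

\end{document}
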